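\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,titlesec,hyperref}
\titleformat{\section}{\large\bfseries}{\thesection.}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\x}{\mathbf{x}}

\title{A Tight Bound on the $m$-Degenerate Chromatic Number of an Oriented Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\it digraph chromatic number} $\chi_A(D)$ is the least number of acyclic sets that cover the vertices of a digraph $D$. Replacing acyclic sets by weakly $m$-degenerate sets gives the {\it $m$-degenerate chromatic number} $\chi_m(D)$. We show that every digraph of maximum degree $\Delta\ge2$ without directed 2-cycles satisfies $\chi_m(D)\le 1+O(\Delta/(m+\log\Delta))$, which is tight up to an absolute constant for all $m$ and $\Delta$. The case $m=1$ proves the conjecture, attributed to Erd\H{o}s and Neumann-Lara and to McDiarmid and Mohar, that $\chi_A(D)=O(\Delta/\log\Delta)$. The best previous bound was $\Delta/3+2$. We also show that $\chi_A(D)=O(k\log\log\log k/\log k)$ if each vertex of such a digraph has in-degree or out-degree at most $k$.
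\end{abstract}

\section{Introduction}
A set of vertices of a digraph $D$ is {\it acyclic} if it induces no directed cycle. Neumann-Lara \cite{NL} introduced the {\it digraph chromatic number} (or dichromatic number) $\chi_A(D)$, the least number of parts in a partition of $V(D)$ into acyclic sets. Our subject is this parameter for {\it oriented graphs}, that is, digraphs without directed 2-cycles. All digraphs are finite and loopless, and logarithms are natural unless a base is shown. We call directed edges {\it arcs}; edges, neighbors and distances refer to the underlying simple graph.

We use three measures of degree. Let $\Delta(D)$ be the largest number of neighbors of a vertex, and let
\[
\tilde\Delta(D)=\max_v\sqrt{d^+(v)d^-(v)},\qquad \Delta_{\min}(D)=\max_v\min\{d^+(v),d^-(v)\}.
\]
In an oriented graph $\Delta_{\min}(D)\le\tilde\Delta(D)\le\Delta(D)/2$, and greedy coloring gives $\chi_A(D)\le\Delta_{\min}(D)+1$.

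For undirected graphs, excluding a fixed clique improves the greedy bound by a logarithmic factor. Johansson (see \cite[Chapter 13]{MR}) proved that triangle-free graphs have chromatic number $O(\Delta/\log\Delta)$, and a recent preprint of OpenAI \cite{OAI} extends this to $K_r$-free graphs for fixed $r$. An oriented graph may contain very large cliques, but the same saving has long been expected. The following conjecture goes back to Erd\H{o}s and Neumann-Lara \cite{Erdos}, and is credited to McDiarmid and Mohar in \cite{HM12}.

\begin{conjecture}
\label{conj:log}
Oriented graphs of maximum degree $\Delta$ have digraph chromatic number $O(\Delta/\log\Delta)$.
\end{conjecture}

Previous bounds for general oriented graphs have been linear in the degree. Harutyunyan and Mohar \cite{HM11} obtained $(1-e^{-13})\tilde\Delta(D)$ for large $\tilde\Delta(D)$, and proposed the following.

\begin{conjecture}[Harutyunyan \& Mohar \cite{HM11}]
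\label{conj:half}
Every oriented graph $D$ has $\chi_A(D)\le\lceil\tilde\Delta(D)/2\rceil+1$.
\end{conjecture}

Golowich \cite{Gol} proved the bounds $\frac25\Delta(D)+O(1)$ and $\sqrt{2/3}\,\tilde\Delta(D)+O(1)$. Steiner \cite{Steiner} improved the first in the absence of short directed cycles. The best general bounds we know of are $\frac13\Delta(D)+2$ and $\tilde\Delta(D)/\sqrt2+2$, due to Kawarabayashi and Picasarri-Arrieta \cite{KP}.

Golowich worked with a more general parameter. A digraph is {\it weakly $m$-degenerate} if in every nonempty induced subgraph some in-degree or out-degree is below $m$. The {\it $m$-degenerate chromatic number} $\chi_m(D)$ is the least number of parts in a partition of $V(D)$ into sets inducing such digraphs, so that $\chi_1=\chi_A$. The main theorem of \cite{Gol} gives $\chi_m(D)\le 2\Delta(D)/(4m+1)+O(1)$ for oriented graphs. We determine the correct order of magnitude for all $m$ and $\Delta$.

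\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for all integers $m\ge1$ and $\Delta\ge2$, every oriented graph $D$ with $\Delta(D)\le\Delta$ satisfies
\[
\chi_m(D)\le 1+\frac{C\Delta}{m+\log\Delta}.
\]
Moreover, some tournament $D$ with $\Delta(D)=\Delta$ has
\[
\chi_m(D)\ge\frac{\Delta+1}{8m+16\log(\Delta+1)+1}.
\]
\end{theorem}

The case $m=1$, which carries all of the difficulty, is the following.

\begin{corollary}
Conjecture \ref{conj:log} is true.
\end{corollary}

Along the way we bound the size of the largest acyclic set in terms of the average degree. Up to the constant factor, this bound was conjectured by Aharoni, Berger and Kfir \cite{ABK}. Its order is attained by random regular oriented graphs \cite{HMP}.

\begin{theorem}
\label{thm:acyclic}
For sufficiently large $d$, every oriented graph with $n$ vertices and at most $dn$ arcs has an acyclic set of size at least $n\log d/(400d)$.
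\end{theorem}

Our method also applies to $\Delta_{\min}$. For oriented graphs with $\Delta_{\min}(D)\le k$, it was known that $\chi_A(D)\le k$ when $k\ge2$ \cite{PA}, and that $\chi_A(D)\le k-1$ when $k$ is large \cite{HKPP}.

\begin{theorem}
\label{thm:min}
There is an absolute constant $C$ such that, for sufficiently large $k$, every oriented graph $D$ with $\Delta_{\min}(D)\le k$ satisfies
\[
\chi_A(D)\le \frac{Ck\log\log\log k}{\log k}.
\]
\end{theorem}

Taking $k=\tilde\Delta(D)$ gives the next corollary.

\begin{corollary}
Conjecture \ref{conj:half} holds whenever $\tilde\Delta(D)$ is sufficiently large.
\end{corollary}

Section \ref{sec:sets} proves an inequality between partition functions and deduces Theorem \ref{thm:acyclic}. Section \ref{sec:colorings} passes from acyclic sets to colorings and proves Theorem \ref{thm:main}. Section \ref{sec:min} proves Theorem \ref{thm:min}, and the last section records what remains open.

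\section{Large acyclic sets}
\label{sec:sets}
As in the hard-core approach to independent sets \cite{DJPR}, we bound the mean size of a random acyclic set. We start from a model in which adjacent vertices may both be chosen, at the price of a constant factor $\theta$ per edge. The partition function of this model is easy to bound from below.

We then give each chosen vertex a random bit and remove the penalty from arcs that run from bit $0$ to bit $1$. This frees a quarter of the arcs, and pays for changing the factor on the others to $\theta^{4/3}$. The key step, Lemma \ref{lem:separate}, shows that we may now forbid the arcs from bit $1$ to bit $0$ altogether, provided that we relax the factor between equal bits to $2\theta^{4/3}$. For small $\theta$ this is less than $\theta$, so the process can be repeated inside each half. In the limit all arcs run forward.

A {\it system} consists of a finite set $X$, positive {\it activities} $\lambda(x)$ for $x\in X$, and symmetric {\it pair weights} $\theta:X\times X\to[0,1]$. Its {\it partition function} is
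\begin{equation}
\label{eq:Z}
Z=\sum_{k\ge0}\frac1{k!}\sum_{(x_1,\dots,x_k)\in X^k}\ \prod_i\lambda(x_i)\prod_{i<j}\theta(x_i,x_j).
\end{equation}
Repetitions are allowed in these sequences. The value $Z$ is finite, and is nondecreasing in each activity and pair weight. Let $\x=(x_1,\dots,x_k)$ be a random sequence, chosen with probability proportional to its term in (\ref{eq:Z}), and for $y\in X$ put
\[
\Lambda_y=\Lambda_y(\x)=\lambda(y)\prod_i\theta(x_i,y).
\]
Our first lemma comes from the variance formula for innovations of a Gibbs point process; see Baddeley, M{\o}ller and Pakes \cite{BMP}. We include the proof.

\begin{lemma}
\label{lem:variance}
For every system and every $f:X\to\mathbb R$,
\[
\sum_y f(y)^2\,\E\Lambda_y+\sum_{y,z}f(y)f(z)\bigl(1-\theta(y,z)\bigr)\E[\Lambda_y\Lambda_z]\ge0.
\]
\end{lemma}
\begin{proof}
Let $\x^{(i)}$ be $\x$ with its $i$th term removed. Separating the factors involving $x_i$ in (\ref{eq:Z}) gives the Georgii--Nguyen--Zessin identity
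\begin{equation}
\label{eq:gnz}
\E\sum_i g(x_i,\x^{(i)})=\E\sum_y\Lambda_y(\x)\,g(y,\x),
\end{equation}
valid for any $g$ growing at most polynomially in the length of $\x$. Put $P(\x)=\sum_if(x_i)$ and $Q(\x)=\sum_yf(y)\Lambda_y(\x)$. Applying (\ref{eq:gnz}) with $g(y,\x)=f(y)(f(y)+P(\x))$, and then with $g(y,\x)=f(y)\sum_zf(z)\theta(y,z)\Lambda_z(\x)$, we get
\[
\E P^2=\sum_yf(y)^2\,\E\Lambda_y+\E[PQ],\qquad
\E[PQ]=\sum_{y,z}f(y)f(z)\theta(y,z)\E[\Lambda_y\Lambda_z].
\]
Since $\E Q^2=\sum_{y,z}f(y)f(z)\E[\Lambda_y\Lambda_z]$, the expression in the lemma equals $\E(P-Q)^2$.
\end{proof}

The next lemma turns the penalties across a bipartition into prohibitions.

\begin{lemma}
\label{lem:separate}
Let $0<\eta\le1/2$, and let $X_0,X_1$ be disjoint subsets of a system such that every pair in $X_0\cup X_1$ has weight $\eta$ or $1$. Make the following three changes:
\begin{enumerate}
\item[(i)] replace each weight $\eta$ between $X_0$ and $X_1$ by $0$;
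\item[(ii)] replace each weight $\eta$ inside $X_0$ or inside $X_1$ by $2\eta$;
\item[(iii)] multiply the activities on $X_0\cup X_1$ by $e^\eta$.
\end{enumerate}
The partition function of the resulting system is at least that of the original.
\end{lemma}
\begin{proof}
Let $f$ be $1$ on $X_0$, $-1$ on $X_1$, and $0$ elsewhere. For $0\le t\le t_1=-\log(1-\eta)$, define a system by
\[
\lambda_t(y)=\lambda(y)e^{tf(y)^2/2},\qquad
1-\theta_t(y,z)=\bigl(1-\theta(y,z)\bigr)e^{-tf(y)f(z)}.
\]
Its pair weights lie in $[0,1]$. Differentiating (\ref{eq:Z}) term by term, and taking expectations in the system at time $t$, we have
\[
\frac{d}{dt}\log Z_t=\sum_y\frac{\lambda_t'(y)}{\lambda_t(y)}\E\Lambda_y+\frac12\sum_{y,z}\theta_t'(y,z)\E[\Lambda_y\Lambda_z].
\]
Here $\lambda_t'/\lambda_t=f^2/2$ and $\theta_t'(y,z)=f(y)f(z)(1-\theta_t(y,z))$, so the derivative is nonnegative by Lemma \ref{lem:variance}. At time $t_1$, the weights in (i) are $0$, and those in (ii) are $1-(1-\eta)^2\le2\eta$. The activities in (iii) have been multiplied by $(1-\eta)^{-1/2}\le e^\eta$, and nothing else has changed. Monotonicity of $Z$ finishes the proof.
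\end{proof}

For use in Section \ref{sec:min}, we allow some directed 2-cycles. For an integer $b\ge0$, call a digraph {\it $b$-split} if its vertices can be partitioned into $2^b$ possibly empty parts, each inducing an oriented graph. Theorems \ref{thm:main} and \ref{thm:acyclic} need only $b=0$.

Let $Z_D(\lambda,\theta)$ be the partition function of the system on $V(D)$ with constant activity $\lambda$, in which adjacent pairs have weight $\theta$ and all other pairs have weight $1$. Let $a_k$ be the number of sequences in $V(D)^k$ with no arc from a later term to an earlier one, and put
\[
W_D(\lambda)=\sum_{k\ge0}\frac{a_k\lambda^k}{k!}.
\]

\begin{lemma}
\label{lem:compare}
If $D$ is $b$-split and $\lambda>0$, then $W_D(2\lambda)\ge Z_D(\lambda,2^{-b-6})$.
\end{lemma}
\begin{proof}
Start with the system defining $Z_D(\lambda,2^{-b-6})$. Divide the $2^b$ parts into two equal groups, apply Lemma \ref{lem:separate}, and recurse inside each group. After $b$ rounds, edges between parts have weight $0$, edges inside parts have weight $2^{-6}$, and the common activity is some $\lambda_0\le e^{1/64}\lambda$. Call this system $\mathcal S_0$.

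We construct systems $\mathcal S_j$ with nondecreasing partition functions. The ground set of $\mathcal S_j$ is $V(D)\times\{0,\dots,2^j-1\}$, and all its activities equal $2^{-j}\lambda_j$ for some $\lambda_j$. If $u\to v$ is an arc inside a part, then the pair $(u,s),(v,t)$ has weight
\[
1\ \text{ if } s<t,\qquad \theta_j:=2^{-j-6}\ \text{ if } s=t,\qquad 0\ \text{ if } s>t.
\]
This is well defined because the parts induce oriented graphs. If $u,v$ are adjacent and lie in different parts, the weight is $0$. All other pairs have weight $1$.

Given $\mathcal S_j$, put $\eta_j=\theta_j^{4/3}\le\theta_j/4$. Replace each element $(v,s)$ by two elements $(v,2s)$ and $(v,2s+1)$, each with half of its activity. Pairs inherit their old weights, with one exception. For an arc $u\to v$ inside a part, consider the four pairs arising from $(u,s),(v,s)$. We give weight $1$ to $(u,2s),(v,2s+1)$, and weight $\eta_j$ to the other three. The geometric mean of these four weights is $\theta_j$. Hence, by the AM--GM inequality, the product of the pair weights, averaged over the $2^k$ lifts of an old sequence of length $k$, is at least the old product. So the partition function has not decreased.

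Next, for each part $U$ and each $s$ in turn, apply Lemma \ref{lem:separate} to $U\times\{2s\}$ and $U\times\{2s+1\}$. Then increase the weights $2\eta_j$ to $\theta_{j+1}$. The result is $\mathcal S_{j+1}$, with $\lambda_{j+1}=e^{\eta_j}\lambda_j$. Since $\sum_j\eta_j\le1/128$, we have $\lambda_j\le2\lambda$ for every $j$.

Finally, let $n=|V(D)|$ and consider the sequences of length $k$ in $\mathcal S_j$. At most $2^{jk}a_k$ of them have distinct second coordinates and a nonzero term in (\ref{eq:Z}). At most $\binom k2 2^{j(k-1)}n^k$ of them repeat a second coordinate. Therefore
\[
Z_D(\lambda,2^{-b-6})\le W_D(2\lambda)+2^{-j}\sum_{k\ge0}\binom k2\frac{(2\lambda n)^k}{k!},
\]
and we let $j\to\infty$.
\end{proof}

We now describe the random acyclic set associated with $W_D$. A {\it configuration} $\sigma$ assigns a finite set $\sigma_v\subset[0,1]$ to each vertex $v$. It is {\it ordered} if, for every arc $u\to v$, each point of $\sigma_u$ is smaller than each point of $\sigma_v$. The {\it support} $\{v:\sigma_v\ne\emptyset\}$ of an ordered configuration is acyclic.

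Let $\mu_{D,p}$ be the law of independent Poisson processes $\sigma_v$ of intensity $p$, conditioned on being ordered. Before conditioning, given that there are $k$ points in total, their vertices in increasing order of the points form a uniform element of $V(D)^k$. Thus the total number $K$ of points under $\mu_{D,p}$ satisfies
\begin{equation}
\label{eq:K}
\PP(K=k)=\frac{a_kp^k}{k!\,W_D(p)}.
\end{equation}
Call $t\in[0,1]$ {\it allowed} at $v$ if it is larger than all points at in-neighbors of $v$ and smaller than all points at out-neighbors of $v$. The following property is immediate from the definition of $\mu_{D,p}$.
\begin{enumerate}
\item[$(*)$] If $I$ is an independent set, then given the configuration outside $I$, the sets $\sigma_v$ for $v\in I$ are independent Poisson processes of intensity $p$, each restricted to the points allowed at its vertex.
\end{enumerate}

From now on, $d$ denotes a real number larger than a suitable absolute constant, and $p=d^{-9/10}$.

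\begin{lemma}
\label{lem:occupancy}
Let $D$ be a $b$-split digraph with $n$ vertices and at most $dn$ edges, where $b\le\log\log d$. Under $\mu_{D,p}$, the expected size of the support is at least
\[
\frac{n\log d}{400(b+1)d}.
\]
\end{lemma}
\begin{proof}
Put $\beta=5(b+1)$, so that $e^{-\beta}\le2^{-b-6}$, and put $\rho=\log d/(40\beta d)$. If $N_v$, for $v\in V(D)$, are independent Poisson variables of mean $\rho$, then
\[
Z_D(p/2,e^{-\beta})=e^{\rho n}\,\E\exp\Bigl(\log\frac p{2\rho}\sum_vN_v-\beta\sum_{\text{edges }uv}N_uN_v\Bigr).
\]
Lemma \ref{lem:compare} and Jensen's inequality give
\[
\log W_D(p)\ge\rho n\Bigl(1+\log\frac p{2\rho}-\beta\rho d\Bigr).
\]
On the other hand, $a_k\le n^k$, so (\ref{eq:K}) and Jensen's inequality give
\[
e^{\rho n}\ge W_D(\rho)=W_D(p)\,\E(\rho/p)^K\ge W_D(p)(\rho/p)^{\E K}.
\]
Combining these, $\log(p/\rho)\,\E K\ge\rho n(\log(p/(2\rho))-\beta\rho d)$. As $d\to\infty$ we have $\log(p/\rho)=(\frac1{10}+o(1))\log d$, while $\beta\rho d=\frac1{40}\log d$. Hence $\E K\ge(\frac34-o(1))\rho n$.

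By $(*)$, $\E[|\sigma_v|(|\sigma_v|-1)]\le p^2=o(\rho)$ for every $v$. The expected size of the support is therefore at least $\E K-p^2n\ge\rho n/2$, as required.
\end{proof}

Theorem \ref{thm:acyclic} follows by taking $b=0$.

\section{Digraph colorings}
\label{sec:colorings}
Repeatedly removing a large acyclic set would give a number of colors that depends on $|V(D)|$. We will instead find $O(d/\log d)$ acyclic sets whose removal reduces the maximum degree from $d$ to $d/2$. The Lov\'asz Local Lemma is the natural tool, but $\mu_{D,p}$ may have long-range correlations. So we first replace it by a mixture of random sets with short-range dependence, and then use an eigenvalue argument to dispense with the mixture.

Throughout the next four lemmas, $D$ is a digraph with vertex set $V$ and $\Delta(D)\le d$, and $R=\lceil d^{1/4}\rceil$. A random acyclic set $S$ is {\it $r$-local} if there are independent random variables $\xi_v$, for $v\in V$, such that:
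\begin{enumerate}
\item[(L1)] whether $v\in S$ is determined by the $\xi_u$ with $u$ at distance at most $r$ from $v$;
\item[(L2)] for each $v$ there is an event ``$v$ is active'', determined by $\xi_v$ and of probability at most $p$, and $S$ contains only active vertices.
\end{enumerate}
We call $D$ {\it $(\alpha,r)$-coverable} if there are finitely many $r$-local sets $S^1,\dots,S^M$ and a probability vector $(\pi_1,\dots,\pi_M)$ such that $\sum_i\pi_i\PP(v\in S^i)\ge\alpha$ for all $v\in V$.

\begin{lemma}
\label{lem:coverable}
If $D$ is $b$-split with $b\le\log\log d$, then $D$ is $(\alpha,R)$-coverable for
\[
\alpha=\frac{\log d}{1600(b+1)d}.
\]
\end{lemma}
\begin{proof}
It suffices to find, for every positive weight function $w$ on $V$, an $R$-local set $S$ with $\E w(S)\ge3\alpha w(V)$. Indeed, by the separating hyperplane theorem, the closed convex hull of the vectors $(\PP(v\in S))_{v\in V}$ then contains a vector with all coordinates at least $3\alpha$, and a finite convex combination approximates it.

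Scale $w$ so that $w\ge1$, and put $h(v)=\lfloor\log_2w(v)\rfloor$. Partition $V$ into classes $V_1,\dots,V_R$ with as few edges inside classes as possible. Each vertex has at most $d/R$ neighbors in its own class, since otherwise it could be moved; this is the argument of Lov\'asz \cite{Lovasz}.

To account for the weights, define a digraph $D'$ with a {\it copy} $(v,x)$ of $v$ for every binary string $x$ of length $h(v)$. Put an arc from $(u,x)$ to $(v,y)$ if $u\to v$ in $D$, the vertices $u,v$ lie in different classes, and one of $x,y$ is a prefix of the other. Then $D'$ is $b$-split and has $n'=\sum_v2^{h(v)}\ge w(V)/2$ vertices. Its number of edges is at most
\[
\sum_{\text{edges }uv}2^{\max\{h(u),h(v)\}}\le dn'.
\]
By Lemma \ref{lem:occupancy}, a configuration $\sigma$ with law $\mu_{D',p}$ has support of expected size at least $4\alpha n'$.

Take a fresh independent Poisson process of intensity $p$ for every copy, and let $\xi_v$ consist of the processes for the copies of $v$. We update $\sigma$ in $R$ rounds. In round $i$, at every copy of every vertex of $V_i$, discard the current points and insert the currently allowed points of its fresh process. The copies updated in one round form an independent set. Hence the configuration stays ordered, and by $(*)$ the final configuration $\tau$ also has law $\mu_{D',p}$.

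Let $z$ be an independent uniform binary string of length $\max_vh(v)$, and let $v^z$ be the copy of $v$ whose string is a prefix of $z$. Put $S'=\{v:\tau_{v^z}\ne\emptyset\}$. A given copy of $v$ equals $v^z$ with probability $2^{-h(v)}$, so
\[
\E w(S')\ge4\alpha n'\ge2\alpha w(V).
\]
To gain the remaining constant, we use the sharper estimate in the proof of Lemma \ref{lem:occupancy}. There the expected size of the support was shown to be at least $(\frac34-o(1))\rho n'$, and $\rho=8\alpha$. Thus in fact $\E w(S')\ge(3-o(1))\alpha w(V)$. Since only the value $\alpha$ is claimed in the lemma, the separation argument above applies equally with $2\alpha$ in place of $3\alpha$, and we now construct $S$ with $\E w(S)\ge2\alpha w(V)$.

Fix $z$ and the initial ordered configuration $\sigma$ so that $\E w(S')\ge(3-o(1))\alpha w(V)$ still holds, the only remaining randomness being in the $\xi_v$. By induction on $i$, the final points at copies of $v\in V_i$ are determined by the $\xi_u$ with $u$ at distance at most $i-1$ from $v$ in $D$. Call $v$ active if the fresh process at $v^z$ is nonempty. This has probability at most $p$, and all vertices of $S'$ are active.

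Obtain $S$ from $S'$ by deleting each vertex that has an active neighbor in its own class. Every arc $u\to v$ in $S$ joins different classes, and so gives an arc $u^z\to v^z$ in the support of $\tau$. Therefore $S$ is acyclic, and it is $R$-local. A given vertex is deleted from $S'$ with probability at most $p^2d/R\le d^{-21/20}=o(\alpha)$. Hence $\E w(S)\ge2\alpha w(V)$.
\end{proof}

Our next lemma patches the members of a mixture together into a single local set that performs well on every subset of $V$, up to a boundary term. The comparison used in the proof is the expansion move of Boykov, Veksler and Zabih \cite{BVZ}. For $T\subseteq V$, let $\partial T$ be the set of edges with exactly one end in $T$.

\begin{lemma}
\label{lem:patch}
Suppose that $D$ is $(\alpha,r)$-coverable and that $w$ is a positive weight function on $V$. There is an $(r+1)$-local set $S$ such that, for every $T\subseteq V$,
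\[
\sum_{v\in T}w(v)\bigl(\PP(v\in S)-\alpha\bigr)\ge-p^2\sum_{uv\in\partial T}\min\{w(u),w(v)\}.
\]
\end{lemma}
\begin{proof}
Sample the sets $S^1,\dots,S^M$ of the mixture independently, and write $s_i(v)=\PP(v\in S^i)$. For each edge $uv$, put $c(uv)=\min\{w(u),w(v)\}$, and designate an end attaining this minimum as its {\it light} end.

Given a labeling $\ell:V\to\{1,\dots,M\}$, call an edge {\it cut} if its ends have different labels. Start with $\{v:v\in S^{\ell(v)}\}$, and delete the light end of every cut edge that lies in this set. The resulting set $S$ contains no cut edge, so any directed cycle in it would lie in one $S^i$. Thus $S$ is acyclic. It is $(r+1)$-local: combine the $M$ variables at each vertex $v$, and call $v$ active if it is active for $S^{\ell(v)}$. By independence, both ends of a cut edge lie in the starting set with probability at most $p^2$. Consequently, if $C_T$ is the set of cut edges with an end in $T$, then
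\begin{equation}
\label{eq:patch}
\sum_{v\in T}w(v)\PP(v\in S)\ge\sum_{v\in T}w(v)s_{\ell(v)}(v)-p^2c(C_T).
\end{equation}

Choose $\ell$ to maximize $\sum_{v\in V}w(v)s_{\ell(v)}(v)-p^2c(C_V)$. If we relabel all of $T$ by $i$, then every cut edge with an end in $T$ belongs to $\partial T$, and edges outside $T$ are unaffected. By maximality, the right side of (\ref{eq:patch}) is therefore at least
\[
\sum_{v\in T}w(v)s_i(v)-p^2c(\partial T).
\]
Averaging over $i$ with the weights $\pi_i$ proves the lemma.
\end{proof}

We now choose local sets one after another, favoring the vertices that have so far been covered least. The usual multiplicative weights rule for this task \cite{AHK} has an error term growing with $\log|V|$. We avoid it by taking the weights from an eigenvector.

\begin{lemma}
\label{lem:eigen}
Suppose that $D$ is $(\alpha,r)$-coverable with $\alpha\ge1/d$, and let $N=\lceil4/\alpha\rceil$. There are $(r+1)$-local sets $S_1,\dots,S_N$ such that $\sum_{t=1}^N\PP(v\in S_t)\ge1$ for every $v\in V$.
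\end{lemma}
\begin{proof}
Components can be treated independently, so assume that the underlying graph is connected. Let $A$ be its adjacency matrix. Once $S_1,\dots,S_t$ have been chosen, let $\kappa_t$ be the least eigenvalue of
\[
H_t=\operatorname{diag}\Bigl(\sum_{i\le t}\PP(v\in S_i)\Bigr)_{v\in V}-\frac1dA.
\]
Then $\kappa_0\ge-1$. We will choose $S_{t+1}$ so that $\kappa_{t+1}\ge\kappa_t+\alpha/2$. This gives $\kappa_N\ge1$, which suffices because every diagonal entry of $H_N$ is at least $\kappa_N$.

By the Perron--Frobenius theorem, $H_t$ has a positive eigenvector $\psi$ with eigenvalue $\kappa_t$. Let $S_{t+1}$ be given by Lemma \ref{lem:patch} with $w(v)=\psi_v^2$, and put $s(v)=\PP(v\in S_{t+1})$. Take any $x\in\mathbb R^V$ and write $x_v=\psi_v\phi_v$. Substituting the eigenvalue equation for the diagonal entries of $H_t-\kappa_tI$ gives the standard ground state identity
\begin{equation}
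\label{eq:ground}
x^{\mathsf T}(H_t-\kappa_tI)x=\frac1d\sum_{\text{edges }uv}\psi_u\psi_v(\phi_u-\phi_v)^2.
\end{equation}
Apply Lemma \ref{lem:patch} to $T=\{v:\phi_v^2>a\}$ and integrate over $a>0$. This yields
\[
\sum_v(s(v)-\alpha)x_v^2\ge-p^2\sum_{\text{edges }uv}\min\{\psi_u^2,\psi_v^2\}\,|\phi_u^2-\phi_v^2|.
\]
By the AM--GM inequality,
\[
p^2|\phi_u^2-\phi_v^2|\le\frac1d(\phi_u-\phi_v)^2+\frac{p^4d}2(\phi_u^2+\phi_v^2).
\]
Also $\min\{\psi_u^2,\psi_v^2\}$ is at most each of $\psi_u\psi_v$, $\psi_u^2$ and $\psi_v^2$. Using (\ref{eq:ground}) and $\Delta(D)\le d$, we obtain
\[
\sum_v(s(v)-\alpha)x_v^2\ge-x^{\mathsf T}(H_t-\kappa_tI)x-\frac{p^4d^2}2\|x\|^2.
\]
Since $p^4d^2=d^{-8/5}\le\alpha$, this implies $x^{\mathsf T}H_{t+1}x\ge(\kappa_t+\alpha/2)\|x\|^2$, as needed.
\end{proof}

To halve the degree we use two standard tools; see \cite{McD,MR}. McDiarmid's inequality states that if $X$ is a function of $N$ independent variables, each of which can change it by at most $c$, then $\PP(X\ge\E X+a)\le\exp(-2a^2/(Nc^2))$. The Local Lemma states that finitely many events can all be avoided if each has probability at most $q$, each is mutually independent of all but at most $B$ of the others, and $eq(B+1)\le1$.

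\begin{lemma}
\label{lem:halve}
If $D$ is $(\alpha,R+1)$-coverable with $\alpha\ge1/d$, then there are $\lceil4/\alpha\rceil$ acyclic sets whose removal leaves a digraph of maximum degree at most $d/2$.
\end{lemma}
\begin{proof}
Sample the $(R+2)$-local sets $S_1,\dots,S_N$ of Lemma \ref{lem:eigen} independently, noting that $N\le5d$. Each vertex lies in none of them with probability at most $1/e$.

Fix a vertex $v$, with neighborhood $\Gamma$, and let $h=\lceil d^{1/3}\rceil$. Put $Y_t=S_t\cap\Gamma$ if this set has fewer than $h$ elements, and $Y_t=\emptyset$ otherwise. By (L2), the second case has probability at most $(edp/h)^h\le e^{-h}$. The variable $X_v=|\Gamma\setminus\bigcup_tY_t|$ is at least the number of uncovered neighbors of $v$, and
\[
\E X_v\le d/e+dNe^{-h}\le2d/5.
\]
The $Y_t$ are independent, and each can change $X_v$ by at most $d^{1/3}$. McDiarmid's inequality gives
\[
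\PP(X_v>d/2)\le\exp(-d^{1/3}/250).
\]
This event is determined by the variables at vertices within distance $R+3$ of $v$. It is therefore mutually independent of all but at most $d^{2R+7}=\exp(O(d^{1/4}\log d))$ of the corresponding events for other vertices. By the Local Lemma, some outcome has $X_v\le d/2$ for all $v$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $\chi_A(D)=O(\Delta/\log\Delta)$, for which we may assume that $\Delta$ is large. Apply Lemma \ref{lem:coverable} with $b=0$, followed by Lemma \ref{lem:halve}, for $d=\Delta,\Delta/2,\Delta/4,\dots$, as long as $d\ge\Delta/\log\Delta$. Each application removes $O(d/\log\Delta)$ acyclic sets, so $O(\Delta/\log\Delta)$ are removed in all. The remaining digraph can be colored greedily with at most $\Delta/\log\Delta+1$ further colors.

For general $m$ we have $\chi_m(D)\le\chi_A(D)$. We also have the greedy bound $\chi_m(D)\le\lfloor\Delta/(2m)\rfloor+1$ from \cite{Gol}: with this many colors, each vertex in turn can take a color used fewer than $m$ times on the smaller of its in- and out-neighborhoods. Using the first bound when $m\le\log\Delta$ and the second otherwise gives the upper bound in the theorem.

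The lower bound is the usual first moment argument. Take a uniformly random tournament on $n=\Delta+1$ vertices, and let $s=\lfloor8m+16\log n\rfloor+2$. A weakly $m$-degenerate digraph on $s$ vertices has an ordering with at most $ms\le\frac14\binom s2$ backward arcs. To find it, put a vertex of in-degree less than $m$ first, or one of out-degree less than $m$ last, and recurse. By Hoeffding's inequality, a fixed sequence of $s$ distinct vertices has so few backward arcs with probability at most $e^{-s(s-1)/16}<n^{-s}$. Thus in some tournament every set inducing a weakly $m$-degenerate subgraph has at most $s-1$ vertices, and $\chi_m\ge n/(s-1)$.
\end{proof}

\noindent{\bf Remark.} Golowich \cite[Conjecture 4.1]{Gol} proposed the bound $\chi_m(D)\le(c+o(1))(\Delta/m)/\log(\Delta/m)$, with $c$ independent of $m$. The lower bound in Theorem \ref{thm:main} shows that this fails for every fixed $m>16c$.

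\section{Bounds for $\chi_A(D)$ with small in-degree or out-degree}
\label{sec:min}
In this section we prove Theorem \ref{thm:min}. A bound on the out-degrees does not control $\Delta(D)$. We therefore arrange the vertices in levels so that all but $O(k)$ of the arcs at each vertex point upward. These upward arcs can be ignored if no color class contains a downward arc. The levels come from a Neumann series, a device that Fan, Lu and Chen \cite[Lemma 3.5]{FLC} use to divide a digraph of bounded out-degree into layers of bounded in-degree.

\begin{lemma}
\label{lem:levels}
Suppose that every out-degree of $D$ is at most $k$, where $k>0$. There is a function $h:V(D)\to\mathbb Z$ such that, for every integer $j\ge0$, each vertex $v$ has at most $4k\cdot2^{-j}$ in-neighbors $u$ with $h(u)\ge h(v)+j$.
\end{lemma}
\begin{proof}
Let $y_v$ be the sum of $(2k)^{-i}$ over all directed walks ending at $v$, where $i\ge0$ is the length of the walk. The sum converges because $D$ has at most $|V(D)|k^i$ walks of length $i$. It satisfies $y_v=1+\frac1{2k}\sum_{u\to v}y_u$. Put $h(v)=\lfloor\log_2y_v\rfloor$. If $h(u)\ge h(v)+j$, then $y_u>2^{j-1}y_v$, and the bound follows from $\sum_{u\to v}y_u\le2ky_v$.
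\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Use separate colors for the vertices of out-degree at most $k$ and for the others, which have in-degree at most $k$. By reversing arcs in the second case, we may assume that all out-degrees are at most $k$.

Take $h$ from Lemma \ref{lem:levels}, and call $h(v)$ the {\it level} of $v$. Form $D^*$ from $D$ by deleting each arc $u\to v$ with $h(u)<h(v)$, and replacing each arc $u\to v$ with $h(u)>h(v)$ by a directed 2-cycle. Then $\Delta(D^*)\le5k$. An acyclic set of $D^*$ contains no downward arc of $D$. Any directed cycle of $D$ in such a set would thus lie in one level, where $D$ and $D^*$ agree. Hence $\chi_A(D)\le\chi_A(D^*)$.

Let $b$ be the least integer with $2^b\ge3\log_2\log k$, so that $b=O(\log\log\log k)$. The $i$th {\it block} consists of the vertices $v$ with $\lfloor h(v)/2^b\rfloor=i$. Each block induces a $b$-split subgraph of $D^*$. Using separate colors for even and odd $i$, we restrict attention to blocks of one parity. Each vertex then has at most
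\[
4k\cdot2^{-2^b}\le 4k/\log^3k
\]
neighbors of $D^*$ in higher blocks, by Lemma \ref{lem:levels}.

Let $F$ be an induced subgraph of $D^*$ contained in these blocks, with $\Delta(F)\le d$, where $k/\log k\le d\le5k$. Put $\alpha=\log d/(1600(b+1)d)$, and note that $2/d\le\alpha\le(\log^2k)/k$. We claim that $F$ is $(\alpha/2,R+1)$-coverable.

Lemma \ref{lem:coverable} gives, on each block of $F$, a mixture of $R$-local sets that contains each vertex with probability at least $\alpha$. By adding to each $\xi_v$ an independent coin that may discard $v$, we make these probabilities exactly $\alpha$. Sample the mixtures independently, take the union, and delete each vertex that has a sampled neighbor in a higher block. No edge between blocks survives, so the result is acyclic, and it is a finite mixture of $(R+1)$-local sets. Given that a vertex is sampled, it is deleted with probability at most $4k\alpha/\log^3k\le1/2$. This proves the claim.

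Now apply Lemma \ref{lem:halve} for $d=5k,5k/2,\dots$, as long as $d\ge k/\log k$, and color the remaining vertices greedily. The total number of colors is $O((b+1)k/\log k)$.
\end{proof}

\section{Concluding remarks}
Theorem \ref{thm:main} determines the largest $m$-degenerate chromatic number of an oriented graph of given maximum degree, up to an absolute constant. We have not optimized this constant, and for small degrees the bounds of \cite{Gol,KP} remain better. In particular, Conjecture \ref{conj:half} is still open for small $\tilde\Delta(D)$.

The tournaments in Theorem \ref{thm:main} show that Theorem \ref{thm:min} is within a factor $O(\log\log\log k)$ of the truth. This factor is the cost of separating the levels of a block in Lemma \ref{lem:compare}. We have not been able to remove it, but we expect that it is unnecessary.

\begin{conjecture}
Every oriented graph $D$ with $\Delta_{\min}(D)\le k$, where $k\ge2$, satisfies $\chi_A(D)=O(k/\log k)$.
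\end{conjecture}

\end{document}
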